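\documentclass{amsart}
\usepackage{amssymb,enumitem}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\TT}{\mathbf{T}}
\newcommand{\KP}{\mathbf{KP}}
\newcommand{\ins}{\operatorname{ins}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\lev}{\operatorname{lev}}
\newcommand{\po}{\preceq_{\mathrm o}}

\title[Bar induction and graph minors]{Bar induction and graph minors:\\ the order type of subcubic graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By the graph minor theorem, the finite graphs of maximum degree three are well quasi ordered under topological minors. The known proof uses $\Pi^1_2$-bar induction, and the published bounds on the strength of the result range from $\psi_0(\Omega_\omega)$ to $\psi_0(\Omega_\omega^{\omega^\omega})$. We show that the maximal order type of this well quasi order is exactly $\psi_0(\Omega_\omega\cdot(\Omega_3+1))$. In particular, the subcubic case of the graph minor theorem cannot be proved from $\Pi^1_1$-comprehension with full induction. The ordinal measures the bar induction in the proof: it has $\Omega_3$~steps, each of which costs~$\Omega_\omega$.
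\end{abstract}

\maketitle

\section{Introduction}

By a theorem of H.~Friedman, N.~Robertson and P.~Seymour~\cite{FRS}, the following are equivalent over $\mathbf{ACA}_0$ (see~\cite{KR} for this formulation and~\cite{simpson} for background):
\begin{enumerate}[label=(\roman*)]
\item the ordinal $\psi_0(\Omega_\omega)$ of $\Pi^1_1\text{-}\mathbf{CA}_0$ is well founded,
\item for each $n$, the finite graphs of tree-width at most $n$ are well quasi ordered under minors.
\end{enumerate}
A sequence $x_0,x_1,\ldots$ in a quasi order $Q$ is bad if there are no $i<j$ with $x_i\leq x_j$, and $Q$ is a well quasi order (wqo) if all bad sequences are finite. The rank of the tree of bad sequences is then the maximal order type $o(Q)$, the largest order type of a linear extension~\cite{dJP,KT}. This ordinal links the combinatorics of $Q$ to proof theory.

For the graph minor theorem without a bound on the tree-width~\cite{XX}, the situation is less clear. M.~Krombholz and M.~Rathjen~\cite{KR} have found that its proof uses $\Pi^1_2$-bar induction. They place its ordinal between $\psi_0(\Omega_\omega)$ and $\psi_0(\Omega_\omega^{\omega^\omega})$, and they ask whether such inductions are necessary. A.~Freund~\cite{freund} names this use of bar induction as a reason to analyse $\Pi^1_4$-statements by well ordering principles, and he carries out such an analysis for $\Pi^1_2$-induction along~$\mathbb N$.

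We take up the motivating problem itself, for the class $\mathcal G$ of finite subcubic graphs (maximum degree at most three) under topological minors. This is the case of the graph minor theorem that underlies Friedman's subcubic graph numbers~\cite{SCG}. We will prove (cf.~Theorem~\ref{thm:main} below)
\begin{equation*}
o(\mathcal G)=\psi_0(\Omega_\omega\cdot(\Omega_3+1)).
\end{equation*}
This exceeds the ordinal $\psi_0(\Omega_\omega\cdot\varepsilon_0)$ of $\Pi^1_1$-comprehension with full induction. It is far below the ordinal $\psi_0(\Omega_\omega^\omega)$ that~\cite{KR} gives for $\Pi^1_1\text{-}\mathbf{CA}_0$ with $\Pi^1_2$-bar induction. We use finite graph theory as a stock of true arithmetical sentences, so we do not claim a formal equivalence over a weak base theory.

Let us explain the upper bound. A subcubic graph without a large clique minor looks locally like a cubic graph on a surface, in which each vertex stands for a subgraph that is attached by three edges. We view these subgraphs as labels from a wqo~$X$. Other parts of the graph are attached along the boundaries of a few faces, and these are labels from a second wqo~$Y$. Let $S(X)$ be the $\Pi^1_2$-statement that such labelled graphs form a wqo for every wqo~$Y$. It is proved by bar induction on the bad sequences in~$X$. In Sections~\ref{sect:networks} to~\ref{sect:step} we arrange the proof so that all other transfinite inductions concern $\Pi^1_1$-statements. Each instance of the induction step needs finitely many hyperjumps, which leads to a cost of $\Omega_\omega$ per step. In Section~\ref{sect:clique} we obtain $X$ from three minimal bad sequences, one for each of the cut sizes $1,2,3$. This bounds the length of the induction by~$\Omega_3$, provided that we can avoid counting each label together with its mirror image. The last summand $\Omega_\omega$ pays for the passage from surfaces to arbitrary graphs. These costs are made precise in Section~\ref{sect:collapse}.

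The lower bound is proved in Section~\ref{sect:lower}. As in~\cite{FRS}, the index $i$ of a term $\psi_i(\Omega_\omega\cdot\alpha+\gamma)$ is represented by the size of a cut. The coefficient $\alpha<\Omega_3$ is represented by a non-planar graph that is attached by three edges in the middle of many nested cycles. Since the indices are unbounded, an embedding of graphs need not respect the tree structure of terms. We show that it reflects their order nevertheless.

The architecture of Sections~\ref{sect:networks} to~\ref{sect:clique}, with its tangles, labelled paintings and induction on label sets, is due to Robertson and Seymour~\cite{XVIII,XIX,XX}. We give the proofs because the exact bound depends on how they are organized. The use of surrounding cycles to straighten a vortex comes from~\cite{XVII,DKMW}. The idea that trees with gap labels from $\omega$ and further labels from a well order $W$ should reach $\psi_0(\Omega_\omega\cdot W)$ appears in~\cite[Section~4]{KR}, which builds on~\cite{TR}.

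\section{Networks and their tangles}\label{sect:networks}

In this section we show how a bad sequence of graphs gives rise to tangles whose surroundings are well quasi ordered.

Unless stated otherwise, graphs are finite and subcubic, with loops and parallel edges allowed. For $x\in Q$ we put $Q_x=\{y\in Q\mid x\not\leq y\}$. For a finite bad sequence~$\sigma$, let $Q_\sigma$ be the intersection of the sets $Q_x$ over its entries. The theory $\TT$ consists of $\Pi^1_1\text{-}\mathbf{CA}_0$ and all true arithmetical sentences. Thus every true statement about finite graphs and their drawings is an axiom. A result marked by $(\TT)$ is provable in $\TT$ for each fixed value of the number~$\theta$.

\begin{definition}
A \emph{network} is a graph with a sequence of \emph{roots}, which are half-edges that count towards the degree. In a labelled network, each vertex has a \emph{reading} in some quasi order for each enumeration of its half-edges. We write $H\preceq G$ if $H$ and $G$ have equally many roots and there are
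\begin{enumerate}[label=(\roman*)]
\item an injection $V(H)\to V(G)$ and bijections between the half-edges at each vertex and at its image, such that each reading is at most the corresponding one,
\item for each edge of $H$, a path in $G$ between the corresponding half-edges, and for the $j$-th root, a path from the corresponding half-edge to the $j$-th root.
\end{enumerate}
The paths must be edge-disjoint, and none of their inner vertices may be an image.
\end{definition}

Whether a set of networks with boundedly many roots is a wqo does not depend on the order of the roots. Indeed, in a sequence that increases up to permutations of roots, two of the accumulated permutations agree. To \emph{cut} an edge is to replace it by two roots, and $G^Z$ results from $G$ by cutting the edges in~$Z$. Since finite products of wqos are wqos, we have the following \emph{gluing principle}: a set of networks with boundedly many roots is a wqo if each member becomes a disjoint union of boundedly many elements of a fixed wqo when boundedly many edges are cut.

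For $A\subseteq V=V(G)$, the induced network $G[A]$ has as roots the edges that leave $A$ and the roots at~$A$. Their number is the \emph{order} $\lambda(A)$. We call $A$ \emph{linked} if $\lambda(C)\geq\lambda(A)$ holds whenever $A\subseteq C\subseteq V$. By Menger's theorem, this means that the roots of $G[A]$ extend to disjoint paths that end in roots of~$G$. If $A$ is linked and connected, then $G[A]$ is a \emph{piece} of~$G$. A piece of a piece is a piece.

The following is a form of the lemma on trees from~\cite{IV,GGW02}. Consider a forest of finite rooted trees in which each node has a \emph{rank} below~$\theta$. A node $y$ is \emph{visible} from $x$ if it is a proper descendant of $x$ and no node strictly between them has smaller rank than~$y$.

\begin{lemma}[$\TT$]\label{lem:trees}
Let the nodes be quasi ordered, with $y\leq x$ whenever $y$ is visible from $x$ and has the same rank. If the nodes do not form a wqo, then there is an infinite bad sequence such that the nodes visible from its members form a wqo.
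\end{lemma}
\begin{proof}
We use external induction on the number of ranks. Let $N$ be the set of nodes of least rank. If $N$ is a wqo, delete it and apply the induction hypothesis. This suffices because a visible node outside $N$ remains visible. Otherwise take a bad sequence in $N$ that is minimal with respect to the size of subtrees, and let $F$ be the forest of proper descendants of its members. By the usual argument, $N\cap F$ is a wqo. If $F$ is a wqo, we are done. If not, the first case applies to~$F$.
\end{proof}

Let $G$ have $k<\theta$ roots. If we join them to a new vertex $r$, then $\lambda$ is the cut function on $V\cup\{r\}$. A \emph{tangle} of order $\theta$ calls one side of each cut of size below $\theta$ \emph{small} and the other one \emph{big}, so that single vertices of $G$ are small and no three small sets cover everything. We write $T_\circ$ for the tangle whose big sets are those containing~$r$.

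\begin{lemma}\label{lem:tangle-tree}
The tangles of order $\theta$ form a tree with root $T_\circ$, with sets $B(T)\subseteq V$ of order below $\theta$ that decrease along branches and are disjoint for incomparable nodes. We have $B(T_\circ)=V$ and the following.
\begin{enumerate}[label=(\alph*)]
\item For $T\neq T_\circ$, the set $B(T)$ is big precisely for $T$ and its descendants.
\item If $T'$ is a proper descendant of $T$, then there is a $T''\neq T$ on the path between them such that $K=B(T'')$ has least order among the sets that are small for $T$ and big for $T'$. No proper subset of $K$ is big for $T'$ and has order at most~$\lambda(K)$.
\item For $T\neq T_\circ$, the set $B=B(T)$ is connected, and each set $A$ satisfies $\lambda(A\cup B)\leq\lambda(A)$ or $\lambda(A\setminus B)\leq\lambda(A)$. If $G$ is connected and $k>0$, then each component of $G-B$ carries a root of~$G$.
\end{enumerate}
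\end{lemma}
\begin{proof}
By~\cite{GGW09}, the tangles of a given order for an integer-valued symmetric submodular function are the nodes of a tree-decomposition in which each tangle lies on the big side of every edge, and which displays a distinguishing cut of least order for any two tangles (cf.~\cite{X}). To make $T_\circ$ a tangle in the sense of that paper, give $r$ a twin that is joined to it by $\theta$ edges. Apply the result to a large multiple of $\lambda$ plus the cardinality of the side without~$r$. This yields (a) and~(b).

For (c), use (b) with $T$ and its parent. If $B$ is split into two nonempty sets, then one has order above $\lambda(B)$, as otherwise one would be big. So $B$ is connected, and submodularity gives the two alternatives. Let $C$ be a component of $G-B$ without roots. Then $B\cup C$ and the complement of $C$ have smaller order than $B$. One of them is small for the parent, against~(b).
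\end{proof}

We give $T$ the rank $\lambda(B(T))$ and compare tangles by comparing the networks $G[B(T)]$, up to the order of roots. The node $T''$ in (b) is visible from~$T$. The nodes other than $T_\circ$ satisfy the hypothesis of Lemma~\ref{lem:trees}, by Menger's theorem and (b), applied to the parent of the upper node.

\begin{definition}
Consider a tangle $T$ and a set $Z$ of at most $\theta$ edges. A set $A\subseteq V$ is \emph{$Z$-linked} if it is small for $T$ and linked in~$G^Z$. We write $W=W(T,Z)$ for the union of $V\setminus B(T)$ and of the sets $B(T')$ that belong to a child $T'$ of $T$ and contain both ends of an edge from~$Z$.
\end{definition}

\begin{lemma}[$\TT$]\label{lem:small-sets}
Consider a set of pairs $(G,T)$ with readings in a wqo, such that the nodes visible from the tangles $T$ form a wqo. Then the networks $G^Z[A\setminus W]$ form a wqo, where $Z$ is as above and $A$ is $Z$-linked.
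\end{lemma}
\begin{proof}
Write $\lambda_Z$ for the order in~$G^Z$. Divide $V\cup\{r\}$ into \emph{blocks}: the maximal sets $B(T')\subseteq A\setminus W$ with $T'$ visible from $T$, the other vertices of $A\setminus W$, and the complement of $A\setminus W$. Their orders are bounded in terms of~$\theta$. We claim that $\lambda_Z$ has bounded branch-width as a function on sets of blocks.

Otherwise this function has a tangle of very large order~\cite{X,GGW09}. A set $C$ with $\lambda(C)<\theta$ splits at most $\theta$ blocks, since all but one are connected. Call $C$ small if the union of the blocks contained in it is small. Boundedly many small sets of bounded order cannot cover all blocks. So we obtain a tangle $T'$ of order $\theta$ in $G$, for which no subset of a block is big. As $A$ and $B(T)$ are big for $T'$, it is a proper descendant of~$T$. Take $K$ as in Lemma~\ref{lem:tangle-tree}(b). The set of the child of $T$ that contains $K$ is big for $T'$, so it is not part of~$W$. Hence $K$ avoids $W$ and contains no edge of~$Z$. From $\lambda_Z(A\cup K)\geq\lambda_Z(A)$ we get $\lambda(A\cap K)\leq\lambda(K)$. Since $A\cap K$ is big for $T'$, this yields $K\subseteq A$. But then $K$ lies in a block, a contradiction.

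By~\cite{GGW02} there is a branch-decomposition of the same width that is linked: for two nested displayed sets, the least order of a set between them is attained by a displayed set. Root it at the complement of $A\setminus W$. Lemma~\ref{lem:tangle-tree}(c) holds for $\lambda_Z$ and the blocks $B(T')$, as these contain no edge of~$Z$. So the least order between two displayed sets does not drop if we allow blocks to be split. By Menger's theorem, Lemma~\ref{lem:trees} applies to the networks induced by displayed sets. If they were no wqo, we would get a bad sequence whose children form a wqo. The leaves form a wqo as well, so this contradicts the gluing principle.
\end{proof}

\begin{proposition}[$\TT$]\label{prop:critical}
Consider an infinite bad sequence of networks with $k<\theta$ roots and readings in a wqo. Assume that their pieces with fewer than $k$ roots form a wqo. Then there are members $G_n$ and tangles $T_n\neq T_\circ$ of order $\theta$ in them such that
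\begin{enumerate}[label=(\alph*)]
\item the networks $G_n[B(T_n)]$ form an infinite bad sequence,
\item no subset of $V(G_n)$ that is big for $T_n$ has order below $k$,
\item the nodes visible from the tangles $T_n$ form a wqo.
\end{enumerate}
\end{proposition}
A sequence of pairs with these properties will be called \emph{critical}.
\begin{proof}
The nodes visible from the tangles $T_\circ$ do not form a wqo, by Lemma~\ref{lem:small-sets} with $A=V$ and $Z=\emptyset$. Those of rank below $k$ do, as they are pieces by Lemma~\ref{lem:tangle-tree}. Let $F$ be the forest of nodes $T\neq T_\circ$ with no node of rank below $k$ on the path from $T_\circ$ to~$T$. It is no wqo, and we apply Lemma~\ref{lem:trees} to it. A node that is visible from a node in $F$ lies in $F$, or it has rank below $k$ and is visible from~$T_\circ$. This gives (a) and~(c). Part~(b) follows from Lemma~\ref{lem:tangle-tree}(b).
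\end{proof}

\section{Paintings and strips}\label{sect:paintings}

We now introduce labelled graphs on surfaces, which we call paintings as in~\cite{XIX}. The main result of this section allows us to absorb a few regions of bounded radius into labels along the boundary.

\begin{definition}
A \emph{painting} is a connected labelled network with a cellular embedding in a closed surface $\Sigma$ and a sequence of disjoint \emph{tracks}. A \emph{hole} is a face that contains a root. A track is a directed path that begins and ends with a root and forms the boundary of a hole between these two roots. We require the following.
\begin{enumerate}[label=(\roman*)]
\item Each vertex is cubic, or it is a \emph{bead}: a vertex of degree two on a track.
\item Each cubic vertex off the tracks is joined to roots or tracks by three edge-disjoint paths.
\item Each cubic vertex is labelled by a connected unlabelled network whose three roots are matched with its half-edges. The six orders of the roots yield the readings.
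\item Each bead has a label in a quasi order~$Y$. Its readings record this label, the number of the track, and whether the enumeration follows the track.
\end{enumerate}
If $\Sigma$ is orientable, we fix an orientation and call the clockwise readings of cubic vertices \emph{proper}. Otherwise all their readings are proper. The painting is \emph{over $X$} if all proper readings lie in~$X$. We write $H\po G$ if $H\preceq G$ holds by an embedding that preserves the ends of each track and the order of its beads.
\end{definition}

Let $S(X)$ be the following statement: for each wqo $Y$, the paintings over $X$ with any given bounds on the Euler genus and the number of roots form a wqo under~$\po$.

When we cut edges of a painting over $X$, each component is a painting over~$X$. Its surface is obtained by capping a thin neighbourhood with discs, and its tracks are intervals of the old ones. The gluing principle holds for $\po$ as well. It also allows us to pass from $\po$ on components to $\preceq$ with the old track numbers.

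\begin{lemma}\label{lem:order}
An embedding $H\preceq G$ that preserves the ends of a track $\tau$ preserves the order of its beads if the image of $\tau$ and the corresponding hole lie in a disc or a sphere.
\end{lemma}
\begin{proof}
Suppose that the image of $\tau$ visits a bead $b$ before a bead $b'$, while $b'$ comes first on the track of~$G$. Then its part from the first root to $b$ and its part from $b'$ to the last root are disjoint paths whose ends alternate around the hole.
\end{proof}

We equip each track $\tau$ with a finite bad sequence $\sigma_\tau$ in $Y$, possibly empty, such that its labels lie in~$Y_{\sigma_\tau}$. The \emph{scheme} of a painting consists of its Euler genus, its number of holes, the multiset of the $\sigma_\tau$, and its number of roots. Schemes are ordered lexicographically, where a multiset decreases when a sequence is replaced by finitely many proper extensions. This order is well founded if $Y$ is a wqo.

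\begin{lemma}\label{lem:scheme}
Let $B$ be a connected set of vertices in a painting~$G$. Assume that each component of $G-B$ contains a root or a vertex of a given track~$\tau$. Then $G[B]$ has smaller genus, or it has the same genus and at most as many holes. If both numbers are unchanged, then each track other than $\tau$ meets $B$ in at most one interval. In particular, a piece with fewer roots has a smaller scheme.
\end{lemma}
\begin{proof}
The genus cannot grow. If it stays the same, then the faces of $G[B]$ in $\Sigma$ are discs. Each hole of $G[B]$ contains a hole of $G$, and exactly one if their numbers agree. Suppose that a vertex $v\notin B$ lies between two vertices of $B$ on a track $\tau'\neq\tau$. A path in $G-B$ joins $v$ to a root or to $\tau$, necessarily on the hole of~$\tau'$. Close it up through the hole. Likewise close up a path in $B$ between the two vertices. The two closed curves cross exactly once, although the first one lies in a disc. For the last claim, note that each component outside a piece contains a root, so that no track needs to be excepted.
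\end{proof}

Next we explain how a track can represent several parallel paths. A \emph{strip label} is a network with a set $J\subseteq\{1,\dots,N\}$ of \emph{lanes}, where $1\in J$. It has a left and a right root for each lane and no other roots, and these pairs are joined by disjoint paths. Strip labels with the same lanes are compared by~$\preceq$.

If all beads of a painting carry strip labels, we form its \emph{expansion} as follows. Substitute each label for its bead, with lane~$1$ on the track. For every other lane, connect the labels that have this lane in the order of the track, leaving the two outermost ends as roots. In Section~\ref{sect:clique} we will also substitute the labels of cubic vertices.

If $H\po G$ and corresponding tracks use the same lanes, then the expansions are related by~$\preceq$. To see this, embed each label into its image. A path through an unused vertex can be continued through its label, along lane~$1$ in the case of a bead. The other lanes are continued through the unused beads, which is possible since the order of beads is preserved.

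\begin{definition}
A \emph{strip decomposition} of $G$ over $X$ with parameter $m$ is a set $Z$ of at most $m$ edges, together with a representation of $G^Z$ as a disjoint union of at most $m$ \emph{exceptional} networks and of expansions of paintings over $X$, with genus at most $m$ and $N\leq m$. Its \emph{parts} are the vertex sets of the exceptional networks and the sets that correspond to single vertices of the paintings.
\end{definition}

We can \emph{detach} a part and make it exceptional, by cutting its edges and, if it lies on a track, all lanes on both sides of it.

\begin{lemma}[$\TT$]\label{lem:reduction}
Let $(G_n,T_n)$ be critical, where the $G_n$ are connected and have roots. If each $G_n$ has a strip decomposition over $X$ with parameter $\theta$ whose parts are single vertices or $Z$-linked, then $S(X)$ fails.
\end{lemma}
\begin{proof}
The set $W=W(T_n,Z)$ has bounded order. Detach all parts that contain an end of an edge leaving~$W$. Each remaining strip label $A$ is the disjoint union of $A\setminus W$ and $A\cap W$. Replace $A\cap W$ by one new vertex on each lane through it. By Lemma~\ref{lem:small-sets}, the modified labels form a wqo. If $S(X)$ holds, then so do the modified expansions. Each of their components has a root and comes entirely from $W$ or entirely from its complement. Hence we still have a wqo when we discard the former. The sets $A\setminus W$ for exceptional $A$ yield a wqo by Lemma~\ref{lem:small-sets}. The rest of $B(T_n)$ consists of boundedly many sets $B(T')$ for children~$T'$. By the gluing principle, the sequence $G_n[B(T_n)]$ is not bad.
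\end{proof}

To construct strip decompositions, we recall some results of Robertson and Seymour. Let $G^\circ$ be a connected network of arbitrary degrees, cellularly embedded in~$\Sigma$. Its \emph{medial graph} $\Gamma$ has a vertex on each edge and root, and an edge across each corner. The faces of $\Gamma$ correspond to the vertices and faces of~$G^\circ$.

For $\Gamma$ we use the tangles of~\cite{X}, which concern vertex cuts. Such a tangle of order $m$ selects a big component of $\Gamma-S$ whenever $|S|<m$. A set of vertices is \emph{free} if it meets the big component of $\Gamma-S$ for each smaller set~$S$. The tangle is \emph{respectful} if each simple closed curve $C$ that meets $\Gamma$ only in fewer than $m$ vertices bounds a disc $\ins(C)$ whose contents are small. On the sphere, all tangles are respectful. On other surfaces, there is a respectful tangle of order $m$ if each non-contractible closed curve meets $\Gamma$ at least $m$ times~\cite{XI}.

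The \emph{radial graph} joins the vertices of $\Gamma$ to the incident faces. For a closed walk $R$ in it, let $\ins(R)$ be the union of $R$ and the discs of its cycles. Vertices, edges and faces of $\Gamma$ are called \emph{atoms}. The \emph{distance} of two atoms is the least $l<m$ such that both lie in $\ins(R)$ for a closed walk of length $2l$, and it is $m$ if there is no such walk. This is a metric with the following properties (see~\cite{XI,XII,XIV}, and~\cite{dvorak,LT} for summaries).
\begin{enumerate}[label=(M\arabic*)]
\item Each atom has distance $m$ from some edge.
\item A connected subgraph that misses the big component of $\Gamma-S$ has diameter bounded in terms of~$|S|$.
\item For a face $a$ and $2\leq l\leq m-3$, some cycle bounds a disc that contains all atoms at distance below $l$ from $a$ in its interior, and none at distance above $l+2$ \cite[(9.2)]{XIV}.
\item If a cycle bounds a disc of radius at most $l$ around a face in it and $m\geq4l+3$, then deleting the interior leaves a respectful tangle. Its order and all distances drop by at most $4l+2$ \cite[(7.10)]{XII}.
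\item Given $\Sigma$ and $z$, there is a $D$ with the following property for $m\geq D$. Take faces at pairwise distance at least $D$, and in each a disc that touches $\Gamma$ in a nonempty free set of \emph{terminals}, at most $z$ in total. If certain pairs of terminals are joined by disjoint arcs in $\Sigma$ outside the discs, then they are joined by disjoint paths in $\Gamma$ \cite[(3.2)]{XII}.
\end{enumerate}

We say that $G$ is \emph{drawn with vortices} of depth $\rho$ if it arises from $G^\circ$ by substituting networks, possibly with further roots, for some \emph{vortex vertices}. In such a vortex, each interval of the surrounding half-edges must be separated from the other ones by at most $\rho$ edges.

Let $T$ be a tangle of $G$ with very large order. Assume that it \emph{avoids the vortices}: after cutting a number of edges that is small compared with this order, the big component still contains an edge of~$G^\circ$. This is automatic if there are no vortices and $T\neq T_\circ$. Then $T$ \emph{induces} a tangle of any prescribed order $m$ in~$\Gamma$. Indeed, given $S$, cut its edges, and in each vortex separate the intervals between them from each other. The edges of $G^\circ$ in the big component lie in a single component of $\Gamma-S$, which we call big. The tangle axioms follow by cutting several such sets at once. In the same way we see:
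\begin{equation}\label{eq:agree}
\parbox{0.85\textwidth}{Each big set of order below $m$ contains both ends of an edge of $G^\circ$ that lies in the big component of $\Gamma-S$.}
\end{equation}

\begin{proposition}\label{prop:strips}
Let $G$ be drawn with at most $p$ vortices of depth $\rho$, and let $\Gamma$ have a respectful tangle of sufficiently large order. Let some faces of $\Gamma$ be \emph{marked}, all within distance $D$ of $p$ centres. Assume that holes, vortex vertices and vertices of degree below three are marked. Assume also that each unmarked vertex has three edge-disjoint paths to marked vertices or to the boundaries of holes. Then $G$ has a strip decomposition with the following properties, whose parameter is bounded in terms of $p,\rho,D$, the genus and the number of roots.
\begin{enumerate}[label=(\alph*)]
\item The cubic vertices of the paintings are unmarked, and the embeddings are inherited from~$G^\circ$.
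\item Every other part is linked in $G^Z$ and lies in one of a family of disjoint discs. Each hole of $G^\circ$ lies in one of these discs, and its boundary avoids the new tracks.
\item If the tangle of $\Gamma$ is induced by $T$, then all parts are small for~$T$.
\end{enumerate}
\end{proposition}
\begin{proof}
Put $j=4D+2$ and $N=j+p\rho+2$. If two centres are close in terms of $N$, drop one and increase~$D$. After at most $p$ such steps, (M3) gives $N$ disjoint concentric cycles of $G^\circ$ around the ball of radius $D$ at each centre. They avoid the vortex vertices and lie in discs of bounded radius, which are disjoint for different centres. We treat each centre $a$ separately.

Let $R_0$ be a radial cycle of length at most $2D$ such that $\ins(R_0)$ contains $a$ and is maximal, or let $R_0=\{a\}$ if there is none. Choose a point $a'$ off the drawing next to~$R_0$. Each atom within distance $D$ of $a$ lies in $\ins(R)$ for a closed walk $R$ of length at most $2D$ that meets $R_0$. Indeed, a walk inside $\ins(R_0)$ can be replaced by $R_0$, and a walk outside would contradict maximality. Now shrink the cycles one after the other, to get cycles $C_1,\dots,C_N$ without vortex vertices that bound minimal discs $\Delta_1\subseteq\dots\subseteq\Delta_N$, each with $a'$ and the previous disc in its interior. The walks $R$ are too short to reach~$C_j$. By (M1), their discs cannot contain the outside of~$\Delta_N$. So the marked faces near $a$ lie in~$\Delta_j$.

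By minimality, each edge of $C_i$ is joined to an edge of $C_{i-1}$, or to $a'$, by an arc that meets the drawing only in vortex vertices. Thus each edge $e$ of $C_i$ has an arc $\gamma_e$ to $a'$ that crosses one edge of each earlier cycle. We let arcs merge when they meet. Fix $\gamma=\gamma_e$ for one edge of~$C_N$. Cut the $N$ edges on $\gamma$, and split each vortex on $\gamma$ by cutting at most $\rho$ edges. This turns $\Delta_N$ into a rectangle with top $C_N$, in which $N$ disjoint paths join $N$ left roots to $N$ right roots.

In any such system of paths, the path $P$ from the top left root avoids~$C_j$. Otherwise follow it until it first meets $C_j$, and continue along an arc~$\gamma_e$. The other $N-1$ paths must cross this arc, which only $j+p\rho$ paths can do. So $P$ runs through a part without vortices, and the other paths and the marked faces lie below it. Choose the system so that the region below $P$ is minimal, and let $J$ be the network on and below~$P$. Then $P$ is the top path of every such system in~$J$.

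Call $L\subseteq V(J)$ a \emph{front} if it is the left side of a cut of size $N$ in $J$ between the left and right roots. Fronts are closed under intersection and meet each path in an initial segment. By Menger's theorem, each edge of $P$ leaves some front. Let $v_1,\dots,v_n$ be the vertices of $P$, let $L_i$ be the least front that contains $v_i$, and put $L_0=\emptyset$. Then $A_i=L_i\setminus L_{i-1}$ meets $P$ in $v_i$ only, and all edges of $J$ between different sets $A_i$ lie on the paths. If the third edge at $v_i$ points upwards, then $A_i=\{v_i\}$, and we keep $v_i$ as a cubic vertex. Otherwise we turn $v_i$ into a bead with strip label~$A_i$. Then $P$ becomes a track, and the paths become its lanes. We detach $V(J)\setminus L_n$ and the boundedly many $A_i$ that contain further roots. The remaining $A_i$ are linked along their lanes. Condition~(ii) for paintings holds because a path to a marked place must meet a new track. This proves (a) and~(b).

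For (c), suppose that a set $A$ of bounded order in $\Delta_N$ is big. The arcs $\gamma_e$ for $e\in C_N$ divide $\Delta_N$ into sectors. Let $U_l$ consist of the vertices in the first $l$ sectors, where vortices are split by cuts of bounded size. Each $A\cap U_l$ has bounded order. Hence $A\cap U_l\setminus U_{l-1}$ is big for some~$l$. A bounded set $S$ separates the $l$-th sector from the rest of $\Gamma$, and we include in $S$ the edges of $G^\circ$ that were cut. By~\eqref{eq:agree}, the big component of $\Gamma-S$ lies in this sector. So it misses the connected subgraph on and outside $C_N$, which contradicts (M1) and~(M2).
\end{proof}

\section{The step of the bar induction}\label{sect:step}

In this section we reduce $S(X)$ to the statements~$S(X_x)$. The \emph{shape} of a painting records the sequences $\sigma_\tau$ and the homeomorphism type of the surface with its orientation, holes, roots and directed tracks. Each scheme allows finitely many shapes.

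\begin{proposition}\label{prop:step}
One can assign a number $\theta(H)$ to each painting $H$, in an arithmetical way, such that $\TT$ proves the following for each~$\theta$. Let $X$ and $Y$ be wqos, and let $H,G_0,G_1,\ldots$ be paintings over $X$ of the same shape, with $\theta(H)\leq\theta$. Assume that
\begin{enumerate}[label=(\roman*)]
\item the paintings over $X$ of each smaller scheme form a wqo,
\item we have $S(X_x)$ for each proper reading $x$ in~$H$.
\end{enumerate}
Then the sequence is not bad with respect to~$\po$.
\end{proposition}

If the conclusion is available for all $\theta$ under assumption~(i) alone, then $S(X)$ follows by induction on schemes. This induction is available in $\TT$, as it concerns a $\Pi^1_1$-statement.

\begin{proof}
Suppose that the sequence is bad. Let $H$ have $k$ roots, $h$ cubic vertices and $b$ beads, and put $z=k+3h+2b$. Take $D$ as in (M5), and larger than the bound from (M2) for two vertices by a suitable constant. Until the set $W$ appears, all bounds depend only on~$H$, and $\theta(H)$ is large compared with them. We pass to subsequences without further mention.

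We first equip the medial graph of each $G_n$ with a respectful tangle of large order, such that no big set of vertices of $G_n$ has order below~$k$. On the sphere, the sequence is bad for $\preceq$ by Lemma~\ref{lem:order}. By (i) and Lemma~\ref{lem:scheme}, Proposition~\ref{prop:critical} applies. We replace the $G_n$ by a critical sequence and take the induced tangles.

In positive genus, a short non-contractible curve would let us cut $G_n$ into paintings of smaller genus, against~(i). So there is a respectful tangle. It selects a big component of $G_n$ whenever few edges are cut. The other components lie in discs, by (M2) and (M3), and so they have smaller schemes. A connected big set of least order is linked. If its order were below $k$, it would have a smaller scheme too, and gluing would give a contradiction.

Call a segment of a track \emph{thin} if its edges miss the big component of $\Gamma-S$ for some $S$ with $|S|\leq z$, and \emph{thick} otherwise. Let $y_1,\dots,y_q$ be the labels along a track of~$H$. The corresponding track of $G=G_n$ is \emph{rich} if it has beads with labels above $y_1,\dots,y_q$, in this order, that divide it into thick segments. We claim that one of the following holds.
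\begin{enumerate}[label=(\arabic*)]
\item Two holes have distance below~$D$.
\item Some track $\tau$ is not rich.
\item For some proper reading $x$ in $H$, there are no $h$ vertices with a proper reading above $x$ that have distance at least $2D$ from each other and from the holes.
\end{enumerate}

Assume that all three fail. Choose images for the beads of $H$ by richness. Choose images for its cubic vertices greedily, at distance at least $D$ from each other and from the holes. As terminals take the roots and the edges at the images. The three terminals at a cubic image are free. Otherwise one of its three paths to the holes avoids the separating set, so that (M2) places it close to a hole.

Suppose that the terminals on some hole are not free. Then they miss the big component $U$ of $\Gamma-S$ for a smaller set~$S$. Some component $Q$ of $\Gamma-U$ contains more of these terminals than neighbours of~$U$. Each thick segment meets $U$, while $Q$ and the hole lie in a disc. Hence $Q$ and $U$ cannot alternate around the hole, and the terminals in $Q$ lie between two successive thick segments. If they are the two edges at a bead, then the track leads from them into $U$ in both directions, so that $Q$ contains two neighbours of~$U$. If they are roots, then cutting the neighbours of $U$ in $Q$ leaves a big set of order below~$k$. Both cases are impossible.

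Since the shapes agree and we have compared proper readings, the edges of $H$ can be drawn in the surface of $G$ as disjoint arcs between the terminals. Now (M5) gives $H\po G$. This contradiction proves the claim. We may assume that the same case holds for all~$n$.

In case (3), mark the holes, the beads and all vertices with a proper reading above~$x$. Proposition~\ref{prop:strips} yields strip decompositions over~$X_x$. On the sphere, this contradicts (ii) and Lemma~\ref{lem:reduction}. In positive genus, the strip labels and exceptional networks lie in discs, so they form a wqo by~(i). From (ii) we get an embedding $G_n\preceq G_{n'}$ with $n<n'$ that respects the decompositions. The old tracks avoid the new ones, so their images stay in the discs. By Lemma~\ref{lem:order} we have $G_n\po G_{n'}$, a contradiction.

In case (1), take a short closed walk $R$ with both holes in $\ins(R)$. Delete the vertices of $G$ on $R$ and the ends of the edges on $R$, and let $B$ be the big component. It lies outside $\ins(R)$. So both holes and all of $G-B$ lie in one face of~$G[B]$.

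In case (2), try to choose the beads greedily. The failure shows that $\tau$ consists of at most $q+1$ thin segments, at most $q+1$ further edges, and at most $q$ segments in each of which no bead has a label above a certain~$y_i$. Delete the ends of the further edges and of the edges that witness thinness. Let $B$ be the big component, enlarged by all components of its complement that contain neither a root nor a vertex of~$\tau$. Then $B$ meets $\tau$ only in segments of the third kind. For these we can extend $\sigma_\tau$ by~$y_i$.

In both cases $G[B]$ has a smaller scheme, where we use Lemma~\ref{lem:scheme} in case~(2). In positive genus, the components of $G-B$ have smaller schemes as well, and we are done. On the sphere, let $Z$ consist of the edges that leave $B$. Then $A=V\setminus B$ is $Z$-linked. By Lemma~\ref{lem:tangle-tree}(c), each vertex of $W=W(T_n,Z)$ is joined within $W$ to a root or to~$A$. Therefore each component of $B\setminus W$ has a smaller scheme, for the same reason as~$B$. The set $B(T_n)$ consists of boundedly many such components, the set $A\setminus W$, and boundedly many sets $B(T')$ for children~$T'$. By (i), Lemma~\ref{lem:small-sets} and gluing, the sequence $G_n[B(T_n)]$ is not bad. This is the final contradiction.
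\end{proof}

\section{From an excluded clique to paintings}\label{sect:clique}

Let $\mathcal G_t$ be the class of subcubic graphs without a $K_t$-minor. We will turn a bad sequence in $\mathcal G_t$ into a set $X$ of controlled order type for which $S(X)$ fails. The first result is finitary. It is important that it yields $Q\preceq G$ for the proper readings themselves, and not just up to a permutation of roots.

\begin{proposition}\label{prop:structure}
For each $t$ there is a $\theta$ with the following property. Let $G$ be a connected unlabelled network with three roots and no $K_t$-minor. Let $T\neq T_\circ$ be a tangle of order $\theta$ for which no big subset of $V$ has order below three. Then $G$ has a strip decomposition with parameter $\theta$ and $Z$-linked parts, in which each proper reading is a piece $Q$ of $G$ with $Q\preceq G$ and fewer vertices.
\end{proposition}
\begin{proof}
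Partition $V$ into as few connected small sets of order at most three as possible, and contract these to get a network~$G^*$. If a set splits one of the classes, we can add or remove the class without increasing the order. So if a class were contained in a set of order at most two, it would be contained in a connected union of classes of order at most two. This union is small, and adding a neighbouring class contradicts minimality. Hence all classes are linked and have order three. It follows that $G^*$ is cubic, that it is $3$-edge-connected when we add $r$, and that its nonempty small sets of order at most three are single vertices. It suffices to decompose $G^*$, with the classes as labels.

The structure theorem~\cite[(3.1)]{XVI} provides the following, with bounds that depend on~$t$. After deleting boundedly many vertices, $G^*$ is an edge-disjoint union of subgraphs that are placed in discs on a surface of bounded genus. The subgraphs meet only in vertices on the boundaries of their discs, and none contains the big side of a separation whose order is small compared with~$\theta$. All but boundedly many have at most three boundary vertices. The others have disjoint discs, and only boundedly many disjoint paths in them join an interval of the boundary to its complement.

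The subgraphs of the second kind yield vortices of bounded depth. Cut the edges at the deleted vertices, and cut off each subgraph of the first kind that has an inner vertex with a root or a deleted neighbour. In any other subgraph of the first kind, the vertices with at least two edges in it form a small set of order at most three. So there is at most one such vertex, and the subgraph can be drawn in its disc. Thus boundedly many cuts leave small components, which we make exceptional, and a network that is drawn with vortices. These are avoided by~$T$.

Consider the induced tangle of the medial graph, with an order that is large in terms of the current bounds. If it is not respectful, then some short curve is non-contractible, or it bounds a disc with big contents in a surface other than the sphere. Cut the edges on this curve and split the vortices on it. The big side now has smaller genus. After boundedly many repetitions, the tangle is respectful.

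We claim that there is a bounded $D$ and, in the orientable case, an orientation with the following property. Let $v$ have distance above $D$ from all holes and vortices. Then for each proper enumeration of its edges, there are disjoint paths in $G^*$ from the $i$-th root to the $i$-th edge. Granting this, mark all faces within distance $D$ of a hole or vortex, and apply Proposition~\ref{prop:strips} to complete the proof.

To prove the claim, merge close centres as before and use~(M3). We get discs $\Delta$ of bounded radius that are far apart and bounded by cycles $C$ of~$G^\circ$. Each $\Delta$ is minimal with a smaller such disc in its interior, and the smaller discs contain large balls around all holes and vortices. Let $O$ be the graph on and outside the cycles, and let $I$ consist of $r$ and all other vertices of~$G^*$. By (M4), the medial graph of $O$ has a respectful tangle with nearly the same distances. Fix a vertex $v_0$ far from the cycles; if there is none, the claim is void.

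No two edges of $O$ separate a whole cycle $C$ from~$v_0$. Indeed, the side of $v_0$ has large diameter, as $v_0$ has three disjoint paths to the cycles. The side of $C$ has large diameter if it meets another cycle. If it does not, then the two edges form a cut of $G^\circ$, in which the side that contains $\Delta$ has large diameter. Either way we contradict~(M2).

We now find three disjoint paths from $r$ to $v_0$ that never step from $O$ to~$I$. Otherwise some set $A$ contains $r$ but not $v_0$, and is left by at most two edges apart from edges between $A\cap O$ and $I\setminus A$. At least three edges leave $A\cap I$, so one of them ends in $A$ on a cycle~$C$. By the previous paragraph, $A$ contains no whole cycle. Hence the two counted edges lie on $C$, the other cycles avoid $A$, and all neighbours of $A\cap I$ lie in~$A$. By the minimality of $\Delta$ and the absence of bridges, all edges that point inwards from $C$ lead to one component of~$I$. This component lies in~$A$. So only two edges leave $A$, which is impossible.

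Fix the initial segments of the three paths in $I$, and take their first edges in $O$ as terminals. The terminals on each cycle are free by (M2), since they are linked to the distant vertex~$v_0$. The edges at any vertex $v$ far from the cycles are free as well. In an orientable surface, disjoint arcs join the three terminals to the edges at $v$ for all enumerations of one sense, which does not depend on~$v$. We declare this sense to be clockwise. In a non-orientable surface, such arcs exist for all enumerations. Now (M5) proves the claim.
\end{proof}

Let $\KP^+$ be Kripke--Platek set theory with infinity, the usual axioms for a predicate of admissible sets~\cite{buchholz}, and all true arithmetical sentences. Consider a model of $\KP^+$ with an infinite chain $u_0\in u_1\in\ldots$ of admissible sets. A tree in $u_j$ has a rank function in $u_j$ or a branch in~$u_{j+1}$. So the sets of natural numbers in $\bigcup_j u_j$ form a model $\mathcal M$ of~$\TT$.

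\begin{proposition}\label{prop:three}
If $\mathcal G_t$ is no wqo in $\mathcal M$, then $\mathcal M$ contains a wqo $X$ such that $S(X)$ fails in $\mathcal M$ and we have $o(X_x)\in u_2$ for all $x\in X$.
\end{proposition}
\begin{proof}
We argue in $\mathcal M$. For $j=1,2,3$ we construct a set $\mathcal S_j\in u_{j-1}$ of connected networks with $j$ roots and no $K_t$-minor. It is no wqo, it contains all pieces with $j$ roots of its members, and their pieces with fewer roots form a wqo.

Let $\mathcal S_1$ contain all such networks with one root. It is no wqo, since Higman's lemma reduces $\mathcal G_t$ to connected graphs, to which we can add a root on a subdivided edge. Given $\mathcal S_j$, take a bad sequence $P_0,P_1,\ldots$ in it that is minimal with respect to the number of vertices. It can be found in~$u_j$. By minimality, the pieces of the $P_n$ with fewer vertices form a wqo.

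For $j<3$, delete the vertex $v$ at the first root of~$P_n$. This leaves at most $j+1$ roots. A proper subset of $V(P_n)$ that contains $v$ has order at least two. Hence each piece of $P_n-v$ with at most $j$ roots is a piece of~$P_n$. By gluing, the networks $P_n-v$ that are connected with $j+1$ roots do not form a wqo. Let $\mathcal S_{j+1}$ consist of their pieces with $j+1$ roots.

For $j=3$, let $X$ consist of the $Q\in\mathcal S_3$ such that some $P_n\succeq Q$ has more vertices. By minimality, the sizes of the $P_n$ do not decrease. So no element of $X$ lies above any~$P_l$. If $P_n$ witnesses $x\in X$, then $P_0,\dots,P_{n-1},x$ is bad and has no infinite bad extension in~$\mathcal S_3$. Its rank is thus an ordinal in~$u_2$. Every bad sequence in $X_x$ extends it, which yields $o(X_x)\in u_2$.

Finally, apply Proposition~\ref{prop:critical} to the $P_n$, with $\theta$ from Proposition~\ref{prop:structure}. The latter gives strip decompositions over $X$, so that $S(X)$ fails by Lemma~\ref{lem:reduction}.
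\end{proof}

\section{Collapsing the bar induction}\label{sect:collapse}

In this section we extract the upper bound, by means of the operator controlled derivations of W.~Buchholz~\cite{buchholz}. We use the collapsing functions of that paper, with $\Omega_0=0$ and $\Omega_i=\aleph_i$ for $0<i\leq\omega$. We write $\psi_i$ and $C_i$ for $\psi_\kappa$ and $C_\kappa$ with $\kappa=\Omega_{i+1}$.

Let $F(a,\theta,u)$ be the $\Delta_0$-formula that expresses the assertion of Proposition~\ref{prop:step} for all $X,Y$ and sequences in $u$, with two changes. The assumptions that certain sets are wqos are to be witnessed by rank functions in~$u$. In assumption~(ii), the statement $S(X_x)$ is replaced by $o(X_x)\in a$. We let $F$ be true when $\theta$ is no natural number. Note that $F$ persists when $u$ is replaced by a smaller admissible set.

\begin{lemma}\label{lem:compact}
For each $\theta$ and $t$ there is an $m\geq2$ such that $\KP^+$ proves the following for all admissible sets $u_0\in\dots\in u_m$.
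\begin{enumerate}[label=(\alph*)]
\item If $\forall b\in a\,\forall\theta'\,F(b,\theta',u_m)$, then $F(a,\theta,u_0)$.
\item If $\forall a\in u_2\,\forall\theta'\,F(a,\theta',u_m)$, then $u_0$ contains a rank function for the tree of bad sequences in~$\mathcal G_t$.
\end{enumerate}
\end{lemma}
\begin{proof}
Otherwise compactness yields a model with an infinite chain, in which the premise holds for all $m$ and the conclusion fails. Form $\mathcal M$ as above. For~(a), let $b=o(X_x)\in a$. Then $o((X_x)_y)\in b$ holds for all $y\in X_x$. So the premise gives $S(X_x)$ in $\mathcal M$, by induction on schemes. Now Proposition~\ref{prop:step} yields the conclusion. For~(b), take $X$ from Proposition~\ref{prop:three}. A painting has finitely many proper readings $x$, and the ordinals $o(X_x)$ for these lie in a single $a\in u_2$. So the premise gives $S(X)$, a contradiction.
\end{proof}

Recall that $\mathcal H_\gamma[a]\vdash^\alpha_\rho\varphi$ denotes derivability in the infinitary system of~\cite{buchholz} with height $\alpha$ and cut rank $\rho$, controlled by the operator $\mathcal H_\gamma$ with the ordinals in the term $a$ as parameters. These operators increase with~$\gamma$. We need three results of that paper.

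\emph{Embedding.} A theorem of $\KP^+$, relativized to $L_{\Omega_n}$ and instantiated by terms of lower level, has a derivation with height and cut rank below $\Omega_{n+1}$, controlled by $\mathcal H_0$ and these terms. This is stated for $\mathbf{KPi}$ and a regular limit of regular cardinals, but the limit assumption serves only for the limit axiom, which we omit. Our extra axioms are harmless, as true $\Delta_0$-sentences about terms of level at most $\omega$ have cut-free derivations of height below~$\varepsilon_0$. The admissibility of each $L_{\Omega_j}$ is derivable too.

\emph{Collapsing.} Let $\varphi$ be $\Sigma$ over $L_{\Omega_{j+1}}$. Assume that the term $a$ is absent or has level $|a|<\Omega_j$, and that $\gamma$ lies in $\mathcal H_\gamma[a]$. From $\mathcal H_\gamma[a]\vdash^\alpha_\rho\varphi$ with $\alpha,\rho<\Omega_\omega$ we then get $\mathcal H_{\gamma'}[a]\vdash^\beta_\beta\varphi$ with $\beta=\psi_j(\gamma')$, for some $\gamma'<\gamma+\Omega_\omega$.

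\emph{Boundedness.} A sentence that is $\Sigma$ over $L_{\Omega_1}$ and has such a derivation of height $\beta<\Omega_1$ holds in~$L_\beta$.

\begin{theorem}\label{thm:upper}
For each $t$ there is a $k$ with $o(\mathcal G_t)<\psi_0(\Omega_\omega\cdot\Omega_3+\Omega_k)$.
\end{theorem}
\begin{proof}
By induction on the level $|a|<\Omega_3$ of a term $a$, we show that
\begin{equation*}
\mathcal H_{\Omega_\omega\cdot(|a|+1)}[a]\vdash^{\Omega_{j+1}+\omega}_{\Omega_{j+1}}\forall\theta\in L_\omega\,F(a,\theta,L_{\Omega_j})
\end{equation*}
holds for all $j\geq3$. Put $\gamma=\Omega_\omega\cdot|a|$. Consider a term $s$ of finite level. The case where it denotes no natural number is trivial, so let it denote $\theta$, and take $m$ from Lemma~\ref{lem:compact}. The induction hypothesis for $j+m$ yields a derivation of $\forall b\in a\,\forall\theta'\,F(b,\theta',L_{\Omega_{j+m}})$ that is controlled by $\mathcal H_\gamma[a]$. We embed Lemma~\ref{lem:compact}(a) with $u_i=L_{\Omega_{j+i}}$ and apply cuts. This derives $F(a,s,L_{\Omega_j})$ under the same operator, with height and cut rank below~$\Omega_\omega$. Collapsing brings both below $\Omega_{j+1}$, under the operator $\mathcal H_{\gamma+\Omega_\omega}[a]$. These bounds do not depend on $s$, so we can introduce the quantifier.

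Now take $m$ as in Lemma~\ref{lem:compact}(b), and put $u_i=L_{\Omega_{i+1}}$. We have just seen that the premise of~(b) has a derivation controlled by $\mathcal H_{\Omega_\omega\cdot\Omega_3}$, with height and cut rank below~$\Omega_\omega$. By embedding and cuts, the same holds for the conclusion. Collapsing and boundedness place a rank function for the bad sequences of $\mathcal G_t$ in $L_\beta$, where $\beta=\psi_0(\gamma')$ with $\gamma'<\Omega_\omega\cdot\Omega_3+\Omega_\omega$.
\end{proof}

\section{Constructing graphs from ordinals}\label{sect:lower}

We now prove the matching lower bound. Fix $k\geq3$ and put $\zeta=\Omega_\omega\cdot\Omega_3+\Omega_k$. To each $\beta<\psi_0(\zeta)$ we will assign first a tree and then a graph.

We use the following standard facts (see~\cite{buchholz,pohlers}). The ordinal $\psi_i(\xi)=C_i(\xi)\cap\Omega_{i+1}$ lies strictly between $\Omega_i$ and $\Omega_{i+1}$ and is closed under addition and the Veblen function~$\varphi$. The function $\psi_i$ is weakly increasing and continuous. We say that $\psi_i(\xi)$ is in normal form if $\xi\in C_i(\xi)$. In this case $\xi<\xi'$ implies $\psi_i(\xi)<\psi_i(\xi')$, and $\psi_j(\xi)$ is in normal form for all $j\geq i$. The ordinals that concern us have finite terms in normal form, built from the $\Omega_j$ with $j\leq\omega$ by $+$, $\varphi$ and the~$\psi_j$. A sum or Veblen term in normal form lies in $C_i(\xi)$ precisely when its arguments do. For $j\geq i$, a normal form $\psi_j(\eta)$ lies in $C_i(\xi)$ precisely when $\eta\in C_i(\xi)\cap\xi$. We write $\lev(\gamma)=i$ if $\Omega_i\leq\gamma<\Omega_{i+1}$.

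\begin{definition}
For $\beta\in C_0(\zeta)\cap\Omega_{i+1}$ we define a tree $\mathsf T_i(\beta)$. Its root has \emph{level} $i$ and \emph{value} $\beta$. The \emph{kind} and the subtrees of the root depend on the normal form of~$\beta$.
\begin{itemize}
\item Kind $0$: we have $\beta<\Omega_i$. The subtree is $\mathsf T_{i-1}(\beta)$.
\item Kind $1$: we have $\beta=\Omega_i$. There is no subtree.
\item Kinds $2$ and $3$: we have $\beta>\Omega_i$, with $\beta=\beta_1+\beta_2$ and $\beta=\varphi\beta_1\beta_2$, respectively. The subtrees are $\mathsf T_i(\beta_1)$ and $\mathsf T_{i+1}(\beta_2)$.
\item Kind $4$: we have $\beta=\psi_i(\xi)$ with $\xi=\Omega_\omega\cdot\alpha+\gamma$ and $\gamma<\Omega_\omega$. Put $c=\max\{\lev(\gamma)-i,0\}$, and call $\omega\cdot\alpha+c$ the \emph{weight}. The subtree is $\mathsf T_{i+1}(\gamma)$ if $c\leq1$, and $\mathsf T_{i+1}(\psi_{i+1}(\xi))$ otherwise.
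\end{itemize}
A node of kind $4$ with $\alpha=\Omega_3$ is \emph{heavy}, and the other nodes above are \emph{plain}. Each plain node gets a further child of level $2$, its \emph{marker}. For kind $4$, the value of the marker is the weight $\delta$, and it has the subtree~$\mathsf T_2(\delta)$. For the other kinds, it is a leaf with value~$0$.

Let $\mathsf T(\beta)$ be $\mathsf T_0(\beta)$ with a new root, the \emph{crown}. Markers, heavy nodes and the crown are \emph{twisted}. The \emph{grade} of a marker is the kind of its parent, that of a heavy node is $5+c$, and that of the crown is $5+k$. An edge has the level of its lower end.
\end{definition}

The trees are finite, because $\gamma$ and the weight involve fewer nested collapsing functions than~$\beta$.

\begin{lemma}\label{lem:subterm}
Let $v$ have level $i$, and let $y$ be a proper descendant such that all nodes after $v$ up to $y$ have level at least~$i$.
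\begin{enumerate}[label=(\alph*)]
\item If $y$ has level $i$, then $\val(y)\leq\val(v)$, with strict inequality if $v$ has kind~$4$.
\item If $v$ and $y$ have kind $4$ and all these levels exceed $i$, then $y$ has smaller weight than~$v$.
\end{enumerate}
Furthermore, all edges at twisted nodes have level at most~$k$.
\end{lemma}
\begin{proof}
For (a), we may assume that the nodes strictly between $v$ and $y$ have level above~$i$. The claim is immediate unless $v$ has kind $4$, say with value $\psi_i(\xi)$. In that case, each node on the way has a value in $C_i(\xi)$ or a value $\psi_j(\xi)$ with $j>i$. This gives~(a).

In (b), it shows that the argument $\Omega_\omega\cdot\alpha'+\gamma'$ of $y$ is at most $\xi=\Omega_\omega\cdot\alpha+\gamma$. We are done if $\alpha'<\alpha$. If $\alpha'=\alpha$ and the number $c$ of $v$ is positive, then that of $y$ is smaller. If $c=0$, then $y$ lies below the marker of $v$. So $\alpha'$ has fewer nested collapsing functions than $\alpha$ and differs from it.

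Finally, let $y$ be heavy with level $j>2$, and let $v$ be its closest ancestor of lower level. Then $v$ has level $j-1$ and kind~$4$. By (b) it is heavy with $c>0$, so that $j\leq\lev(\gamma)<k$.
\end{proof}

Given a map $f$ between the nodes of two trees, we say that an edge \emph{carries} the edge $uu'$ if it lies between $f(u)$ and~$f(u')$.

\begin{definition}\label{def:immersion}
An \emph{immersion} is a map $f:\mathsf T(\beta)\to\mathsf T(\beta')$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item Twisted nodes go to twisted nodes of at least the same grade. If the grades are equal, then no other node has the same image.
\item Plain nodes $u$ go to plain nodes, and the edge to the marker of $f(u)$ carries the edge to the marker of~$u$.
\item An edge carries no edge of higher level. If it carries an edge of the same level, then it is \emph{saturated}: it carries no other edge.
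\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:reflect}
If there is an immersion $f:\mathsf T(\beta)\to\mathsf T(\beta')$, then $\beta\leq\beta'$.
\end{proposition}
\begin{proof}
The map $f$ preserves the crown. On plain nodes it is injective and does not decrease the kind, as one sees from the markers. Call nodes $u$ and $v$ of the same level $i$ \emph{aligned} if the edge above $v$ carries the edge above~$u$. Then $f$ maps precisely the subtree of $u$ into the subtree of~$v$. The children of the crowns are aligned. So it suffices to prove $\val(u)\leq\val(v)$ for aligned nodes, by induction on the height of~$u$.

Note that $f$ does not decrease the weight of $u$ or its descendants, by~(i) and the induction hypothesis for markers. All nodes from $v$ to $f(u)$ have level at least~$i$. By Lemma~\ref{lem:subterm}(a) we may replace $v$ by the last one of level~$i$.

If $v$ is a marker, then $f(u)=v$ and $u$ is a marker. Either $u$ has value $0$, or the two children are aligned. If $v$ has kind at most $3$, then $u$ is plain and its kind is at most that of~$v$. If $u$ has kind at most $1$ and $v$ has kind at least $1$, then $\val(u)\leq\Omega_i\leq\val(v)$. Otherwise we have $f(u)=v$, and the kinds are both $0$ or both in $\{2,3\}$. The edges from $v$ to its parent and its marker are saturated. Hence the other children of $u$ and $v$ are aligned according to their levels. We conclude by the induction hypothesis, since $+$ and $\varphi$ are monotone and a Veblen normal form exceeds the sum of its arguments.

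Now let $v$ have kind~$4$. Let $u'$ be a proper descendant of $u$ with level $i$ that is reached through levels at least~$i$. We show $\val(u')<\val(v)$ by a side induction. All nodes from $v$ to $f(u')$ have level at least~$i$. If one of them, other than $v$, has level $i$, then it is aligned with a node after $u$ on the path to~$u'$. The claim then follows from the main induction hypothesis and Lemma~\ref{lem:subterm}(a). So assume that there is no such node. If $u'$ does not have kind $4$, use the side induction and the closure properties of~$\val(v)$.

Let $u'$ have kind~$4$. For nodes of equal level, a smaller weight implies a smaller value. By Lemma~\ref{lem:subterm}(b), we are done unless $f(u')=v$ and the weights are equal. In that case no other node is mapped to $v$, and the edge of level $i+1$ below $v$ carries the one below~$u'$. So all edges at $v$ are saturated, and none is left to carry the edge above~$u'$. This completes the side induction.

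The same reasoning gives $\val(u)<\val(v)$, unless $u$ has kind $4$ and $f(u)=v$ has the same weight. Then the children of level $i+1$ are aligned, and the induction hypothesis shows that the argument of $u$ is at most that of~$v$.
\end{proof}

We turn to graphs. A \emph{nest} with $M$ spokes is a cylindrical wall. It consists of concentric cycles of length $2M$, its \emph{rings}, whose vertices point alternately inwards and outwards. Consecutive rings are joined by $M$ \emph{rungs}, with which they form a \emph{band}. In a \emph{twisted nest}, two adjacent rungs of each band exchange their outer ends. For $M\geq4$ this makes each band non-planar. In both cases we fix $M$ disjoint \emph{spokes}, which are paths from an inward vertex of the first ring to an outward vertex of the last.

\begin{definition}
Put $w=k+1$, and let $M_0$ and $n_0$ be large in terms of~$w$. The graph $G(\beta)$ contains a nest for each node of~$\mathsf T(\beta)$. A twisted node of grade $g$ gets a twisted nest with $M_0$ spokes and $(g+1)n_0$ rings. A plain node gets an ordinary nest, whose numbers of spokes and rings are large compared with the sizes of the twisted nests and with the levels of the edges at this node.

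For each edge of level $i$ we add $i+1$ edges between the two nests. They join outer ends of spokes of the child to ends of spokes of the parent, where no spoke is used twice. In the parent we use inner ends if the child is a marker, and outer ends otherwise. We do this so that each maximal connected set $\Pi$ of plain nodes yields a plane graph in the shape of a thickened tree. The edges that leave it do so from the outer face, except for those that lead to its markers.
\end{definition}

\begin{proposition}\label{prop:graphs}
If $G(\beta)$ is a topological minor of $G(\beta')$, then there is an immersion of $\mathsf T(\beta)$ into~$\mathsf T(\beta')$.
\end{proposition}
\begin{proof}
We identify $G(\beta)$ with its image. An edge $e$ of $\mathsf T(\beta')$ with level $i$ determines a cut of $G(\beta')$, which cuts at most $i+1$ edges of~$G(\beta)$. Contract each set $\Pi$ in $\mathsf T(\beta')$ to a point. By Lemma~\ref{lem:subterm}, the remaining cuts have size at most~$w$. For such a cut, all uncut rings of a node $u$ of $\mathsf T(\beta)$ lie on the same side, since they are joined by more than $w$ spokes. These sides point to a unique twisted node or set $\Pi$, the \emph{location} of~$u$.

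Assume that $u$ is located at~$\Pi$. In $G(\beta')$, contract each part beyond an edge that leaves $\Pi$ to a single vertex. This yields a plane graph with a \emph{centre} of degree three in each nest, and with \emph{outer vertices} of degree at most $w$ on the outer face. We claim that the number of bands of $u$ that meet an outer vertex is bounded in terms of~$w$.

Each outer vertex meets at most $2w$ bands, since these must be cut. So if the claim fails, we find $4(2w+1)$ points of the nest in distinct outer vertices, on bands that are far apart. Divide them into four equal intervals $A_1,\dots,A_4$ along the outer face. By (M5), applied to the nest without its exchanged rungs, there are disjoint paths that match $A_1$ with $A_3$ and $A_2$ with~$A_4$. Their segments between outer vertices form non-crossing chords of a polygon. Extend these to a triangulation, and extend the intervals to cover all outer vertices. Some edge of the triangulation joins two opposite intervals, by Sperner's lemma. Its ends meet all $2w+1$ paths between the other two intervals, which their degrees do not allow. This proves the claim.

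Call a band \emph{clean} if it avoids the outer vertices. A cut of size at most three in a band has at most one of its cubic vertices on one side. Hence a clean band remains a subdivision of itself when the centres are contracted, and so it is planar. It follows that a twisted node $u$ is located at a twisted node, which we call~$f(u)$. All but $2w$ rings of $u$ lie in the nest of~$f(u)$. By counting vertices, we get Definition~\ref{def:immersion}(i), and we see that each plain node $u$ is located at a set~$\Pi$.

For such a $u$, call a ring \emph{good} if it is the inner ring of a clean band and is not the first ring. The parts of $G(\beta)$ inside and outside a good ring are connected, and they attach to it alternately. Paths cannot cross at a centre, so the two parts lie on opposite sides of the ring in the plane. The outside part contains the nest of the crown, and so it meets an outer vertex. Hence the inside part meets none. The image of the marker of $u$ is therefore contracted to the centre of some node of $\Pi$, which we call~$f(u)$. This gives Definition~\ref{def:immersion}(ii). Each good ring bounds a disc that contains this centre.

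We observe the following for each node $u$ and each edge $e$ of~$\mathsf T(\beta')$. If $e$ cuts at most $j+1$ edges of the nest of $u$, where $j$ is the level of an edge at $u$, then some uncut ring of $u$ lies on the same side of $e$ as~$f(u)$. This is clear for twisted~$u$. For plain $u$, take an uncut good ring. If $e$ lies within $\Pi$, then its cut runs from the outer face to the outer face, so it avoids the disc of the ring. If not, use that no ring lies entirely beyond an edge that leaves~$\Pi$.

It remains to prove Definition~\ref{def:immersion}(iii). An edge $uu'$ of level $j$ gives $j+1$ disjoint paths along spokes, each of which meets all rings of $u$ and~$u'$. Assume that $e$ carries $uu'$ and has level at most~$j$. By the observation, $e$ cuts all these paths. So $e$ has level $j$ and cuts nothing else. If it carried a second edge, then the observation would apply to the ends of that edge as well. So $e$ would cut one of its paths, which are disjoint from the previous ones.
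\end{proof}

Together with the previous section, this yields our main result.

\begin{theorem}\label{thm:main}
The finite subcubic graphs under topological minors have maximal order type
\begin{equation*}
o(\mathcal G)=\psi_0(\Omega_\omega\cdot(\Omega_3+1)).
\end{equation*}
The same holds for the simple subcubic graphs.
\end{theorem}
\begin{proof}
By continuity, the right side is the supremum of the ordinals $\psi_0(\Omega_\omega\cdot\Omega_3+\Omega_k)$. The graphs $G(\beta)$ are simple and subcubic. By Propositions~\ref{prop:reflect} and~\ref{prop:graphs}, the map $\beta\mapsto G(\beta)$ sends descending sequences to bad sequences. This gives the lower bound.

Conversely, each subcubic graph $H$ is a topological minor of all graphs with a $K_t$-minor, for sufficiently large~$t$. So a bad sequence that starts with $H$ continues in $\mathcal G_t$. We get $o(\mathcal G)\leq\sup_t(o(\mathcal G_t)+1)$, and Theorem~\ref{thm:upper} gives the upper bound.
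\end{proof}

\begin{corollary}
The statement that $\mathcal G$ is a wqo is not provable from $\Pi^1_1$-comprehension and induction for all formulas.
\end{corollary}
\begin{proof}
The statement implies that the Kleene--Brouwer order on the tree of bad sequences in $\mathcal G$ is well founded. This is a primitive recursive order of type at least $o(\mathcal G)$, while the theory has proof-theoretic ordinal $\psi_0(\Omega_\omega\cdot\varepsilon_0)$ (see~\cite{pohlers}).
\end{proof}

\end{document}
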